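\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[A Paneitz-type problem in convex domains]{Sign-changing solutions for a Paneitz-type problem in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: We study the critical biharmonic equation
\[
\Delta^2u=|u|^{\frac{8}{N-4}}u\quad\text{in }\Omega\subset\R^N
\]
in domains without holes. For every sufficiently large $N$ divisible by $16$, we show that Pohozaev's nonexistence theorem fails for this equation. Under Dirichlet conditions there are nontrivial solutions in strictly convex domains arbitrarily close to a ball. Under Navier conditions there are infinitely many solutions in the ball itself, and infinitely many finite energy solutions in the half-space.

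\vspace{3mm}
\noindent{\bf Keywords}: Biharmonic equation; critical Sobolev exponent; Pohozaev identity; sign-changing solutions; reduction method; free boundary.

\section{Introduction and statement of main results}

Let $\Omega$ be a bounded domain of $\R^N$, $N\ge5$, and let $p=\frac{N+4}{N-4}$. We consider the equation
\begin{equation}\label{eq}
\Delta^2u=|u|^{p-1}u\quad\text{in }\Omega,
\end{equation}
with either Dirichlet or Navier boundary conditions,
\begin{align}
u=\partial_\nu u=0&\quad\text{on }\partial\Omega,\label{dir}\\
u=\Delta u=0&\quad\text{on }\partial\Omega.\label{nav}
\end{align}
Equation \eqref{eq} is the flat model of the constant $Q$-curvature equation for the Paneitz operator, and it is conformally invariant.

For the second order problem $-\Delta u=|u|^{4/(N-2)}u$ in $\Omega$, $u=0$ on $\partial\Omega$, the role of the domain is classical. Pohozaev's identity \cite{Po} and unique continuation exclude all nontrivial solutions in star-shaped domains. Solutions exist if $\Omega$ has a small hole \cite{Co} or, more generally, nontrivial $\mathbb Z_2$-homology \cite{BC}.

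The existence theory for \eqref{eq} has followed the same pattern. Solutions have been found in domains with nontrivial topology \cite{BWW,EO} and in contractible perturbations of such domains \cite{GGSq}. In domains with a shrinking hole, Alarc\'on and Pistoia \cite{AP} constructed concentrating solutions, and Chen and Huang \cite{CH} constructed sign-changing towers of bubbles.

Whether a hole, or some substitute for it, is really needed has been much less clear. Pucci and Serrin \cite{PS} excluded nontrivial solutions of the Dirichlet problem in star-shaped domains for supercritical exponents. At the critical exponent their identity only gives $\Delta u=0$ on the boundary of a strictly star-shaped domain, which is one condition short of zero Cauchy data. This is enough to exclude positive solutions (Oswald \cite{Os}). Positive solutions of the Navier problem in star-shaped domains were excluded by Mitidieri \cite{Mi} and van der Vorst \cite{V}. In the ball there are no nontrivial radial solutions under either boundary condition \cite{GGSq,LS}. The case of general sign-changing solutions is a long-standing open problem, see \cite[Chapter 7]{GGSw} and \cite{LS}. The same difficulty in the half-space is the reason why boundary bubbles have to be allowed in Struwe-type decompositions \cite{GGSq,Ma}.

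We show that nonexistence is false. For a small function $\varphi$ on $\Sp$, put
\[
\Omega_\varphi=\{r\omega:\ \omega\in\Sp,\ 0\le r<1+\varphi(\omega)\}.
\]

\begin{theorem}\label{thD}
There is $N_0$ with the following property. Let $N\ge N_0$ be a multiple of $16$. For every $\tau>0$ there is $\varphi$ with $\|\varphi\|_{C^{4,1/2}(\Sp)}<\tau$ such that problem \eqref{eq}, \eqref{dir} has a sign-changing solution $u\in C^{4,1/2}(\overline{\Omega}_\varphi)$ in $\Omega_\varphi$. In particular, the critical Dirichlet problem has nontrivial solutions in some strictly convex domains.
\end{theorem}

For the Navier problem the domain need not be perturbed. We treat the Steklov conditions at the same time; the Navier case is $d=0$. For positive solutions of the Steklov problem see \cite{BGW}.

\begin{theorem}\label{thN}
Let $N$ be as in Theorem \ref{thD} and let $d<N$. In the unit ball $B_1$, equation \eqref{eq} with the conditions $u=\Delta u-d\,\partial_\nu u=0$ on $\partial B_1$ has a sequence of sign-changing classical solutions $u_k$ with $\int_{B_1}|u_k|^{p+1}\to\infty$.
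\end{theorem}

\begin{corollary}\label{cor}
Let $N$ be as in Theorem \ref{thD}. Problem \eqref{eq}, \eqref{nav} in the half-space has classical solutions of finite and arbitrarily large energy.
\end{corollary}

The restriction on $N$ comes from the symmetries that we use and from two computations for large $N$. We do not treat the other dimensions, nor the Dirichlet problem in the exact ball.

Let us describe the idea. Suppose that $\Delta^2u=F$, where $F$ is radial and supported well inside the ball $B_R$, and set $m_0=\int F$, $m_2=\int|x|^2F$. If $m_2=R^2m_0\neq0$, there is a solution with $u=\partial_\nu u=\Delta u=0$ on $\partial B_R$, so the Pohozaev identity is no obstruction. We therefore look for an entire solution whose source has isotropic second moments and a small, adjustable total mass. We build it from three concentric shells of bubbles. Each shell carries a periodic pattern of positive and negative bubbles on a union of flat tori. Seen from a distance it is a charged surface, and its charge can be prescribed by choosing the periods. The three shells are in equilibrium, and $m_0$ changes sign as the charges vary. Finally the boundary is inserted, as a free boundary in the Dirichlet case.

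The proof is a Lyapunov--Schmidt reduction. The use of the number of bubbles as a parameter and of weighted sup norms goes back to Wei and Yan \cite{WY}; see \cite{GPY} for lattices of polyharmonic bubbles. The closest constructions are the entire solutions of del Pino, Musso, Pacard and Pistoia \cite{DMPP1,DMPP2}, which concentrate on circles and tori, their polyharmonic version \cite{GLW}, and the doubling construction of Medina and Musso \cite{MM}. Sun, Wei and Yang \cite{SWY} used entire solutions with vanishing leading term at infinity to solve the Brezis--Nirenberg problem in the three-dimensional ball. Local Pohozaev identities replace some of the reduced equations, as in \cite{PWY}. The free boundary problem has the loss of derivatives that is typical of Schiffer-type problems \cite{FMW}. We avoid it by differentiating the unknown, a device familiar from \cite{KNS}.

Section \ref{prel} introduces the approximate solution. The main results are proved in Section \ref{scheme} from three propositions. These are established in Sections \ref{redu}, \ref{expa} and \ref{free}. The Appendix contains the computations that are postponed.

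\section{Preliminaries}\label{prel}

Throughout, $N=16l$ with $l$ large and $s=N-4$. In particular $p\le7/6$. After dividing $u$ by a constant we write \eqref{eq} as $\Delta^2u=f(u)$, where $f(u)$ is the positive multiple of $|u|^{p-1}u$ for which the bubbles \cite{Lin}
\[
U_{\mu,\xi}(x)=\Big(\frac{\mu}{\mu^2+|x-\xi|^2}\Big)^{s/2}
\]
are solutions. Let $\K F=c_N|x|^{-s}*F$ be the inverse of $\Delta^2$ on $\R^N$. Then
\begin{equation}\label{mom}
c_N\int f(U_{\mu,\xi})=\mu^{s/2},\qquad c_N\int|x-\xi|^2f(U_{\mu,\xi})=\frac N2\mu^{s/2+2}.
\end{equation}
By \cite{LW}, every solution in $D^{2,2}(\R^N)$ of $\Delta^2\phi=f'(U_{\mu,\xi})\phi$ is a linear combination of $\partial_\mu U_{\mu,\xi}$ and $\partial_{\xi_q}U_{\mu,\xi}$, $q=1,\dots,N$.

Put $\Lambda u=x\cdot\nabla u+\frac s2u$. Pohozaev's identity consists of the two formulas
\begin{gather}
f(u)\Lambda u=\frac1{p+1}\operatorname{div}\big(x\,uf(u)\big),\label{poh1}\\
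\int_\Omega\Delta^2u\,\Lambda u=\int_{\partial\Omega}\Big(\Lambda u\,\partial_\nu\Delta u-\Delta u\,\partial_\nu\Lambda u+\frac12(x\cdot\nu)(\Delta u)^2\Big).\label{poh2}
\end{gather}
We fix a smooth radial function $\chi\ge0$, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$.

\subsection*{The symmetries}
We identify $\R^N$ with $\R^2\otimes\R^2\otimes M_2\otimes\R^l$, where $M_2=\R^2\otimes\R^2$ is the space of $2\times2$ matrices. Let $e(\theta)=(\cos\theta,\sin\theta)$. Let $\mathrm{Dih}(k)\subset O(2)$ be generated by the rotation through $\pi/k$ and the reflection $e(\theta)\mapsto e(-\theta)$. For large integers $k_1,k_2,n$, with $n$ odd, let $G\subset O(N)$ be the tensor product of
\[
\mathrm{Dih}(k_1),\quad \mathrm{Dih}(k_2),\quad \mathrm{Dih}(2n),\quad \mathrm{Dih}(4)
\]
and the group of signed permutations of the basis $e_1,\dots,e_l$ of $\R^l$. Each factor is absolutely irreducible, hence so is $G$. Thus a $G$-invariant measure has zero first moments, and its matrix of second moments is a multiple of the identity.

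Consider the unit vectors $e(\theta_1)\otimes e(\theta_2)\otimes M\otimes e_a$. Let $\mathcal T_X$ be the set of those with $\sqrt2M\in O(2)$. Let $\mathcal T_Y$ be the set of those with $M=e(\theta_3)\otimes e(b\pi/4)$ and $b\in\mathbb Z$. These sets are disjoint unions of $2l$ and $4l$ flat three-dimensional tori, respectively. Each torus has volume $2\pi^3$ and orthonormal coordinates $(\theta_1,\theta_2,\theta_3)$, where $\theta_3$ is the angle of $M$. We denote by $\mathsf m_X,\mathsf m_Y$ the uniform probability measures on $\mathcal T_X,\mathcal T_Y$. Set
\[
\eta=\frac\pi{k_1},\quad L=\frac{k_1}{k_2},\quad H=\frac{k_1}{2n},\qquad
P_0=(0,0),\quad P_1=\Big(0,\frac L2\Big),\quad P_2=\Big(\frac12,\frac L2\Big).
\]
Let $\omega_i^X$ and $\omega_i^Y$ be the points with $(\theta_1,\theta_2)=\eta P_i$, $a=1$, and $M=I/\sqrt2$ or $M=e(0)\otimes e(0)$, respectively. We need two facts.

(G1) On each torus of $\mathcal T_Y$, the orbit $G\omega_i^Y$ is a rectangular lattice with spacings $\eta,L\eta,H\eta$. On each torus of $\mathcal T_X$, the orbit $G\omega_i^X$ has spacings $\eta,L\eta,H\eta/2$. Indeed, $\mathrm{Dih}(2n)$ and $\mathrm{Dih}(4)$ generate $\mathrm{Dih}(4n)$, because $n$ is odd. All six orbits have $\mathfrak n=Nk_1k_2n$ points.

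(G2) The stabilizer of any of these points fixes only the line through it. In the factors $\R^2$ and $\R^l$ this follows by using reflections. For $M=I/\sqrt2$ one uses conjugation by $\mathrm{Dih}(2)$.

\subsection*{The pattern on one shell}
For $i,i'\in\{0,1,2\}$ define
\[
S_{ii'}(L)=\sum_{v\in\mathbb Z\times L\mathbb Z}|P_i-P_{i'}+v|^{-s},\qquad
T_{ii'}(L)=\sum_{v\in\mathbb Z\times L\mathbb Z}|P_i-P_{i'}+v|^{-s-2},
\]
omitting the singular term. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lattice}
If $N$ is large, there are $L_*\in(1.2,1.3)$ and continuous functions $b(L)=(1,b_1,b_2)$ and $\lambda(L)$ on $[1.2,L_*]$ such that
\[
S(L)b(L)=(\lambda(L),0,0),\qquad \lambda<0\text{ on }[1.2,L_*),\qquad\lambda(L_*)=0.
\]
Moreover, at $L=L_*$:
\begin{itemize}
\item[(i)] $b_1,b_2<0$ and $Q:=1+b_1+b_2>0$;
\item[(ii)] $\Sigma:=-(s+2)\sum_{i,i'}T_{ii'}b_ib_{i'}|b_i|^{4/s}>0$;
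\item[(iii)] the matrix $\mathsf S=(S_{ii'})_{i,i'=1,2}$ is invertible, and so is the linear map
$\mathsf T(y_1,y_2)=\big(\sum_{i'=0}^2T_{ii'}b_{i'}(y_i-y_{i'})\big)_{i=1,2}$, where $y_0=0$.
\end{itemize}
\end{lemma}

\subsection*{The three shells}
We shall put a shell of type $Y$ with charge $1$ on the unit sphere, and two shells of type $X$ with charge $-A$ on the spheres of radii $e^{t_-}<1<e^{t_+}$. For $\bullet\in\{X,Y\}$ let
\[
\Gamma_\bullet(t)=\iint(2\cosh t-2x\cdot y)^{-s/2}\,d\mathsf m_X(x)\,d\mathsf m_\bullet(y).
\]
The forces on the two shells of type $X$, and the moments of the symmetric configuration $t_\pm=\pm t$, are
\begin{gather*}
\mathcal F_\pm(t_-,t_+)=-A\,\Gamma_Y'(t_\pm)+A^2\,\Gamma_X'(t_\pm-t_\mp),\\
m_0=1-2A\cosh\frac{st}2,\qquad m_2=1-2A\cosh\frac{(s+4)t}2 .
\end{gather*}

\begin{lemma}\label{shells}
If $N$ is large, there is $C_0$ such that for every large $R$ one can find $t=t_R\in(0.1,1)$ and $A\in(C_0^{-1},1)$ with
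\[
\mathcal F_\pm(-t_R,t_R)=0,\qquad m_2=R^2m_0,\qquad C_0^{-1}\le|m_2|\le C_0 .
\]
The Jacobian matrix $J$ of $(\mathcal F_-,\mathcal F_+)$ at $(-t_R,t_R)$ satisfies $\|J^{-1}\|\le C_0$.
\end{lemma}

\subsection*{The approximate solution}
From now on $N$ is fixed. We choose first $R$ large, then $\delta>0$ small, and then $k_1$ large. Put
\[
c_s=2\sum_{m\ge1}m^{2-s}\int_{\R^2}(1+|y|^2)^{-s/2}dy,\qquad
\beta=\frac{\Sigma\,(1-A^{4/s})}{2^{s-2}-1}>0 .
\]
By Lemma \ref{lattice} there are $L_\delta\to L_*$ and $H_\delta\to\infty$ such that
\begin{equation}\label{tune}
\lambda(L_\delta)=-(\beta+\Sigma)\delta^2,\qquad c_sQ^2L_*^{-1}H_\delta^{2-s}=\beta\delta^2 .
\end{equation}
Let $k_2$ be the integer nearest to $k_1/L_\delta$, and $n$ the odd integer nearest to $k_1/(2H_\delta)$. Then $(L,H)\to(L_\delta,H_\delta)$ as $k_1\to\infty$.

The symbol $o(1)$ refers to $\delta\to0$, with $R$ fixed and $k_1\ge k_1(R,\delta)$, and is uniform in all other parameters. Constants $C$ may depend on $R$ but not on $\delta$ or $k_1$. Constants denoted by $C_0$, and those in the symbols $O(R^{-j})$, do not depend on $R$ either.

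The shells are labelled by $j\in\{-,0,+\}$. We set $\omega_{0,i}=\omega_i^Y$, $\omega_{\pm,i}=\omega_i^X$, and
\[
\sigma_0=1,\quad\sigma_\pm=-1,\qquad a_0^*=1,\quad a_\pm^*=A,\qquad t_0^*=0,\quad t_\pm^*=\pm t_R .
\]
The parameters $\mathbf p=\big(t_\pm,(a_j^{4/s},\zeta_j,y_j)_j\big)$, with $\zeta_j,y_j\in\R^2$, vary in the compact convex set $\mathcal O$ given by
\[
|t_\pm-t_\pm^*|\le R^{-4},\qquad|a_j^{4/s}-(a_j^*)^{4/s}|\le R^{-5},\qquad|\zeta_j|\le\delta^{3/2},\qquad|y_j|\le\delta^{3/2}.
\]
We put $t_0=0$, $y_{j,0}=0$ and $z_j=b(L)+(0,\zeta_j)$. Let $\Xi$ be the union of the nine orbits $\Xi_{j,i}=e^{t_j}(1+\eta y_{j,i})\,G\omega_{j,i}$. For $\xi\in\Xi_{j,i}$ set
\[
\mu_\xi=e^{t_j}\eta\delta\,|a_jz_{j,i}|^{2/s},\qquad\sigma_\xi=\sigma_j\operatorname{sgn}z_{j,i},\qquad U_\xi=U_{\mu_\xi,\xi}.
\]
Let $Z_{\xi,0},\dots,Z_{\xi,N}$ be the derivatives of $U_{\mu,\xi}$ with respect to $\mu,\xi_1,\dots,\xi_N$ at $\mu=\mu_\xi$, and let $\hat Z_{\xi,q}=\chi\big(\frac{x-\xi}{\eta\delta}\big)Z_{\xi,q}$.

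Away from the shells the bubbles create a field of size
\[
\eps=Q\,\mathfrak n\,(\eta\delta)^{s/2}\le C\eta^{s/2-3}=o(1).
\]
The effect of the boundary will be represented by a term $\eps h$. Here $h$ belongs to the set $\mathcal H$ of $G$-invariant functions on $\overline B_{2R}$ with $\|h\|_{C^{0,1}}\le R^{-5}$. This is a compact convex subset of $C(\overline B_{2R})$. The approximate solution is
\[
V=\sum_{\xi\in\Xi}\sigma_\xi U_\xi+\eps h .
\]
Finally, let $\mathsf m_j$ be the image of $\sigma_ja_je^{st_j/2}\mathsf m_\bullet$ under $x\mapsto e^{t_j}x$, where $\bullet$ is the type of the $j$-th shell.

\section{Scheme of the proof}\label{scheme}

The first proposition, proved in Section \ref{redu}, solves the equation up to finitely many multipliers.

\begin{proposition}\label{P1}
For $(\mathbf p,h)\in\mathcal O\times\mathcal H$ there are a Lipschitz function $u$ on $\overline B_{2R}$ and numbers $c_{\xi,q}$ such that
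\begin{equation}\label{proj}
u=\eps h+\K F\ \text{ in }\overline B_{2R},\qquad F=1_{B_{2R}}f(u)+\sum_{\xi,q}c_{\xi,q}\hat Z_{\xi,q}.
\end{equation}
The functions $u$ and $F$ are $G$-invariant. The function $u\in C(\overline B_{2R})$ and the numbers $c_{\xi,q}$ depend continuously on $(\mathbf p,h)$. Moreover:
\begin{itemize}
\item[(a)] $\|\eps^{-1}F\|_{L^1}\le C_0$, and $c_N\eps^{-1}F-\sum_j\mathsf m_j\to0$ weakly as measures;
\item[(b)] $|u|\le C\eps$ at any fixed positive distance from the spheres $|x|=e^{t_j}$;
\item[(c)] $u=\sigma_\xi U_\xi\,(1+o(1))$ in $B(\xi,\eta\delta)$.
\end{itemize}
\end{proposition}

The annuli $\mathcal R_j=\{|\log|x|-t_j^*|<1/30\}$ are disjoint and contained in $B_3$. Define
\[
\mathcal P_j=c_N\eps^{-2}\int_{\mathcal R_j}\big(F-f(u)\big)\Lambda u .
\]
Since $F-f(u)$ is a combination of the test functions $\hat Z_{\xi,q}$, an integration by parts shows that $\mathcal P_j$ is continuous on $\mathcal O\times\mathcal H$. The following result is proved in Section \ref{expa}.

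\begin{proposition}\label{P2}
There are continuous maps $\mathcal A_j=(\mathcal A_{j,0},\mathcal A_{j,1},\mathcal A_{j,2})$ and $\mathcal B_j=(\mathcal B_{j,1},\mathcal B_{j,2})$ on $\mathcal O\times\mathcal H$ such that all $c_{\xi,q}$ vanish if $\mathcal A_j=0$, $\mathcal B_j=0$ and $\mathcal P_j=0$ for all $j$. They satisfy
\begin{align}
b(L)\cdot\mathcal A_j&=\delta^2\,\Sigma\,\big(a_j^{4/s}-(a_j^*)^{4/s}\big)+o(\delta^2),\label{E1}\\
(\mathcal A_{j,1},\mathcal A_{j,2})&=\mathsf S\zeta_j+o(\delta^{3/2}),\qquad
\mathcal B_j=\mathsf Ty_j+o(\delta^{3/2}).\label{E2}
\end{align}
In addition,
\begin{equation}\label{E3}
\mathcal P_\pm=\mathcal F_\pm(t_-,t_+)+O(R^{-5}).
\end{equation}
\end{proposition}

The third ingredient concerns the boundary. Fix a radial $\varrho\in C_c^\infty(B_{1/8})$ with $\int\varrho=1$ and $\int|x|^2\varrho=0$. By the mean value formula for biharmonic functions,
\begin{equation}\label{mean}
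\varrho*|x|^{-s}=|x|^{-s}\quad\text{for }|x|>1/8 .
\end{equation}
Our model source is $F_*=\varrho+\frac1{2N}\Delta\varrho$. It satisfies $\int F_*=\int|x|^2F_*=1$.

Let $\Upsilon_\varphi(x)=\big(1+\vartheta(|x|)\varphi(x/|x|)\big)x$, where $\vartheta$ is smooth, $\vartheta=0$ on $[0,1/2]$ and $\vartheta(1)=1$. For small $\varphi$ this is a diffeomorphism of $\overline B_1$ onto $\overline\Omega_\varphi$. The next proposition is proved in Section \ref{free}.

\begin{proposition}\label{P3}
There is a continuous, $O(N)$-equivariant map $g\mapsto(\varphi_g,w_g)$ from a neighbourhood of $F_*$ in $C^{0,1/2}(\overline B_1)$ into $C^{2,1/2}(\Sp)\times C^2(\R^N)$, with $\varphi_{F_*}=0$, such that
\[
\Delta^2w_g=g\circ\Upsilon_{\varphi_g}^{-1}\ \text{ in }\Omega_{\varphi_g},\qquad w_g=0\ \text{ outside }\Omega_{\varphi_g}.
\]
Moreover $w_g\in C^{4,1/2}(\overline\Omega_{\varphi_g})$, and $(\nabla^2w_g)\circ\Upsilon_{\varphi_g}$ depends continuously on $g$ in $C^{2,1/2}(\overline B_1)$. If $g\to F_*$ in $C^{2,1/2}$, then $\varphi_g\to0$ in $C^{4,1/2}$.
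\end{proposition}

\noindent{\it Proof of Theorem \ref{thD}.}
{\it Step 1. The far field.} Given $(\mathbf p,h)$, we rescale by setting
\[
u_R(x)=\frac{c_NR^{s+2}}{\eps m_2}u(Rx),\qquad h_R(x)=\frac{c_NR^{s+2}}{m_2}h(Rx),\qquad F_R(x)=\frac{c_NR^{N+2}}{\eps m_2}F(Rx).
\]
Then $u_R=h_R+\K F_R$ on $\overline B_2$. By Proposition \ref{P1}(a),(b) and \eqref{proj}, $u/\eps$ is bounded in $C^{0,1}(\overline B_{2R}\setminus B_4)$. Hence $F_R=O(\eps^{p-1})$ in $C^{0,1}(B_2\setminus B_{4/R})$.

By Proposition \ref{P1}(a), Lemma \ref{shells} and the $G$-invariance, the first moments of $\chi F_R$ vanish and
\[
\int\chi F_R=1+O(R^{-2}),\qquad\int x_ix_k\,\chi F_R=\frac{\delta_{ik}}N+O(R^{-4}),\qquad\int|x|^3|F_R|=O(R^{-1}).
\]
Define
\[
\hat F=\varrho*(\chi F_R)+(1-\chi)F_R .
\]
Taylor's formula gives $\varrho*(\chi F_R)=F_*+O(R^{-1})$ in every $C^k$ norm. Therefore
\begin{equation}\label{close}
\|\hat F-F_*\|_{C^{0,1}(B_2)}=O(R^{-1}).
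\end{equation}
By \eqref{mean},
\begin{equation}\label{same}
\K F_R=\K\hat F\quad\text{for }|x|\ge1/2 .
\end{equation}

{\it Step 2. The fixed point.} Let $\mathcal S$ be the set of $G$-invariant $\varphi$ with $\|\varphi\|_{C^{2,1/2}}\le\tau_0$, where $\tau_0$ is small and fixed. It is compact and convex in $C^1(\Sp)$. We define a map $(\mathbf p,h,\varphi)\mapsto(\mathbf p',h',\varphi')$ on $\mathcal O\times\mathcal H\times\mathcal S$. The parameters $\mathbf p'$ are obtained by subtracting from $(t_-,t_+)$, $a_j^{4/s}$, $\zeta_j$ and $y_j$ the quantities
\[
J^{-1}(\mathcal P_-,\mathcal P_+),\qquad\frac{b(L)\cdot\mathcal A_j}{\delta^2\Sigma},\qquad\mathsf S^{-1}(\mathcal A_{j,1},\mathcal A_{j,2}),\qquad\mathsf T^{-1}\mathcal B_j,
\]
respectively. By Proposition \ref{P2} and Lemma \ref{shells}, $\mathbf p'\in\mathcal O$. Next, with $g=\hat F\circ\Upsilon_\varphi$, we put
\[
\varphi'=\varphi_g,\qquad h'_R=w_g-\K\hat F .
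\]
Since $F_*\circ\Upsilon_\varphi=F_*$, estimate \eqref{close} gives $\|g-F_*\|_{C^{0,1}}=O(R^{-1})$. So $\varphi'\in\mathcal S$ for large $R$. Also $\|h_R'\|_{C^{0,1}}\le C_0$, so that $\|h'\|_{C^{0,1}}=O(R^{-s-2})$ and $h'\in\mathcal H$.

The function $g$ is bounded in $C^{0,1}$ and depends continuously on $(\mathbf p,h,\varphi)$ in $C^0$, hence also in $C^{0,1/2}$. Thus the map is continuous, and Schauder's theorem gives a fixed point.

At the fixed point $\mathcal A_j=0$, $\mathcal B_j=0$, $\mathcal P_\pm=0$, and
\[
u_R=w_g+\K(F_R-\hat F).
\]
Hence $\Delta^2u_R=F_R$ in $\Omega_\varphi$. By \eqref{same}, $u_R$ vanishes on $\partial\Omega_\varphi$ together with its first and second derivatives. Formulas \eqref{poh1} and \eqref{poh2} on $R\,\Omega_\varphi$ give $\mathcal P_-+\mathcal P_0+\mathcal P_+=0$, so $\mathcal P_0=0$. By Proposition \ref{P2} all multipliers vanish. Therefore $u$ solves $\Delta^2u=f(u)$ in $R\,\Omega_\varphi$ with Dirichlet conditions. It changes sign by Proposition \ref{P1}(c). The function $R^{s/2}u(Rx)$ is a solution in $\Omega_\varphi$.

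{\it Step 3. Regularity of the domain.} Let $R\to\infty$, with $\delta$ small depending on $R$. By Step 1 and Proposition \ref{P3}, the derivatives of $u_R\,$ of order at most three converge uniformly on $\overline\Omega_\varphi\setminus B_{1/8}$, after composition with $\Upsilon_\varphi$, to those of
\[
u_\circ=w_{F_*}-\K F_*+c_N\Big(1+\frac1{2N}\Delta\Big)|x|^{-s}.
\]
This function is radial and biharmonic in $0<|x|<1$, and $u_\circ=u_\circ'=u_\circ''=0$ at $|x|=1$. So $\Delta u_\circ$ is a multiple of $|x|^{2-N}-1$, and the multiple is nonzero because $u_\circ$ is singular at the origin. It follows that $u_\circ$ has no zeros in $0<|x|<1$, and that $u_\circ'''(1)\ne0$.

Hence, writing $\mathrm d=\operatorname{dist}(x,\partial\Omega_\varphi)$, we have $|u_R|\ge\mathrm d^3/C_0$ and $|\nabla^ku_R|\le C_0\mathrm d^{3-k}$ for $k\le3$ in $\Omega_\varphi\setminus B_{1/8}$. Consequently $|\nabla^kf(u_R)|\le C_0\mathrm d^{3p-k}\le C_0$ there for $k\le3$. On this set $F_R$ equals $f(u_R)$ times a constant of size $O(\eps^{p-1})$. Thus $g\to F_*$ in $C^{2,1/2}$, and Proposition \ref{P3} gives $\varphi\to0$ in $C^{4,1/2}$. \qed

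\medskip
\noindent{\it Proof of Theorem \ref{thN}.}
For $\rho$ near $1$, let $w$ solve
\[
\Delta^2w=\hat F\ \text{ in }B_\rho,\qquad w=\Delta w-\frac d\rho\,w_r=0\ \text{ on }\partial B_\rho,
\]
and extend $w$ by zero. This elliptic problem is uniquely solvable, because the Steklov eigenvalues of the unit ball are $N+2\ell$, $\ell\ge0$, and $d<N$. The right-hand side of \eqref{poh2} for $w$ equals
\[
\mathcal P_\partial=\int_{\partial B_\rho}\Big(\rho\,w_r\,\partial_r\Delta w+\frac{d(N-d)}{2\rho}\,w_r^2\Big).
\]
If $\hat F$ is replaced by $F_*$, then $w$ is radial. Testing the equation with $1$ and with $\rho^2-|x|^2$ gives, on $\partial B_\rho$,
\[
\partial_r\Delta w=\frac1{|\partial B_\rho|},\qquad w_r=\frac{1-\rho^2}{2(N-d)|\partial B_\rho|}.
\]
So in this case $\mathcal P_\partial$ is a smooth function $\mathcal P_*(\rho)$ with a simple zero at $\rho=1$. In general, \eqref{close} and Schauder estimates give $\mathcal P_\partial=\mathcal P_*(\rho)+O(R^{-1})$.

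We repeat Step 2, replacing $\varphi\in\mathcal S$ by $\rho\in[1-\tau_0,1+\tau_0]$ and setting
\[
\rho'=\rho-\mathcal P_\partial/\mathcal P_*'(1),\qquad h'_R=w-\K\hat F .
\]
For $\tau_0$ small and $R$ large, this is a continuous map of a compact convex set into itself. At a fixed point $\mathcal P_\partial=0$, and $u_R=w$ near $\partial B_\rho$. As before, \eqref{poh1} and \eqref{poh2} give $\mathcal P_0=0$, and all multipliers vanish. After a dilation we obtain a solution in $B_1$ with the required boundary conditions. By Proposition \ref{P1}(c) it changes sign and satisfies $\int|u|^{p+1}\ge\mathfrak n/C$, which tends to infinity as $\delta\to0$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
Take $d=2$ in Theorem \ref{thN}. On $\partial B_1$ we have $u=0$ and $\Lambda^2u=\Delta u-2u_r=0$. In the variable $t=\log|x|$, this says that $|x|^{s/2}u$ and its second derivative vanish at $t=0$. So the extension $u(x)=-|x|^{-s}u(x/|x|^2)$, $|x|>1$, is of class $C^3$, and it is an entire solution of finite energy. A M\"obius transformation that maps the unit sphere onto a hyperplane turns it into an entire solution that is odd with respect to this hyperplane. Such a solution satisfies \eqref{nav} there. \qed

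\section{The finite dimensional reduction}\label{redu}

In this section we prove Proposition \ref{P1}. We use the variable $x/(\eta\delta)$ and multiply all solutions by $(\eta\delta)^{s/2}$, keeping the same letters. Let $B$ be the image of $B_{2R}$, let $\tilde h$ be the image of $\eps h$, and put $D=1/\delta$. Now $C^{-1}\le\mu_\xi\le C$. For some fixed $\kappa>0$ the balls $B(\xi,2\kappa D)$ are disjoint, and
\begin{equation}\label{count}
\#\big(\Xi\cap B(x,r)\big)\le C(1+r/D)^3\quad\text{for all }x\text{ and }r .
\end{equation}
With $r_\xi=1+|x-\xi|$, we introduce the weights
\[
W=\sum_\xi r_\xi^{-s},\qquad
\Phi=\sum_\xi D^{-4}r_\xi^{-4}(D+r_\xi)^{4-s},\qquad
\Psi=\sum_\xi D^{-7/2}r_\xi^{-8}(D+r_\xi)^{7/2-s},
\]
and the norms $\|\phi\|_*=\sup|\phi|/\Phi$ and $\|g\|_{**}=\sup|g|/\Psi$. Their properties are collected in Lemma \ref{weights}. On $B$ we have $|\tilde h|\le C\mathfrak n(\eta\delta)^s\le CW$. Thus $|V|\le CW$, and $|\tilde h|\le D^{-N}$ when $k_1$ is large.

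\begin{lemma}\label{lin}
For every $g$ with $\|g\|_{**}<\infty$, the problem
\begin{equation}\label{linp}
\phi=\K\Big(1_Bf'(V)\phi+g+\sum c_{\xi,q}\hat Z_{\xi,q}\Big),\qquad\int\phi\,\hat Z_{\xi,q}=0\ \text{ for all }\xi,q,
\end{equation}
has a unique solution, and $\|\phi\|_*+D^s\max|c_{\xi,q}|\le C\|g\|_{**}$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero for $(\phi,c)\in C(\overline B)\times\R^{(N+1)\#\Xi}$, and the equation extends $\phi$ to $\R^N$. So it is enough to prove the estimate.

{\it Step 1. The multipliers.} Since $Z_{\xi,q}=\K(f'(U_\xi)Z_{\xi,q})$ and $\K$ is symmetric,
\begin{equation}\label{test}
\int Z_{\xi,q}\Big(\big(1_Bf'(V)-f'(U_\xi)\big)\phi+g+\sum c_{\xi',q'}\hat Z_{\xi',q'}\Big)=0 .
\end{equation}
The matrix $\big(\int Z_{\xi,q}\hat Z_{\xi,q'}\big)_{q,q'}$ is diagonal, with entries bounded below. The terms with $\xi'\ne\xi$ contribute $O(D^{-s})\max|c|$. For fixed $T$, the difference $f'(V)-f'(U_\xi)$ tends to zero uniformly on $\{r_\xi\le T\}$. On the complement we use Lemma \ref{weights}(iii),(v). Letting $T\to\infty$, we obtain
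\begin{equation}\label{mult}
D^s\max|c_{\xi,q}|\le C\|g\|_{**}+o(1)\|\phi\|_* .
\end{equation}

{\it Step 2. The function $\phi$.} Suppose that $\|\phi\|_*=1$ and $\|g\|_{**}\to0$ along a sequence $\delta\to0$. By \eqref{mult}, $\|\sum c_{\xi,q}\hat Z_{\xi,q}\|_{**}\to0$. Let $\theta_T$ be the supremum of $|\phi|/\Phi$ over $\{\min_\xi r_\xi\le T\}$. Lemma \ref{weights}(iii),(iv) gives
\[
1\le C(\theta_T+T^{-4})+o(1).
\]
So $\theta_T$ stays away from zero for a large fixed $T$. By Lemma \ref{weights}(i) and elliptic estimates, for suitable $\xi$ a subsequence of $D^s\phi(\xi+\cdot)$ converges locally uniformly to a function $\phi_\infty\not\equiv0$ with
\[
\Delta^2\phi_\infty=f'(U_{\mu,0})\phi_\infty,\qquad|\phi_\infty|\le C(1+|x|)^{-4}.
\]
By Liouville's theorem $\phi_\infty=\K(f'(U_{\mu,0})\phi_\infty)$. Iterating this identity gives $|\phi_\infty|\le C(1+|x|)^{-s}$, and so $\phi_\infty\in D^{2,2}(\R^N)$. Nondegeneracy and the orthogonality conditions now force $\phi_\infty=0$, a contradiction.
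\end{proof}

\noindent{\it Proof of Proposition \ref{P1}.}
The function $u=V+\phi$ solves \eqref{proj} if $\phi$ solves \eqref{linp} with $g=\mathcal E+\mathcal N(\phi)$, where
\[
\mathcal E=1_Bf(V)-\sum_\xi\sigma_\xi f(U_\xi),\qquad\mathcal N(\phi)=1_B\big(f(V+\phi)-f(V)-f'(V)\phi\big).
\]
In $B(\xi,\kappa D)$ we have $|V-\sigma_\xi U_\xi|\le CD^{-s}\le CU_\xi$, and therefore $|\mathcal E|\le CD^{-s}r_\xi^{-8}$. Outside these balls $|\mathcal E|\le CW^p$. By Lemma \ref{weights}(i),(ii), $\|\mathcal E\|_{**}\le C$.

Since $1<p<2$, we have $|f'(a+b)-f'(a)|\le C|b|^{p-1}$. By Lemma \ref{weights}(ii),(iii), on any fixed ball of the norm $\|\cdot\|_*$,
\[
\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_{**}\le CD^{-4(p-1)}\|\phi_1-\phi_2\|_* .
\]
The contraction principle gives a solution, unique in a large fixed ball, with
\begin{equation}\label{bounds}
|\phi|\le C\Phi,\qquad|c_{\xi,q}|\le CD^{-s},\qquad\Big|F-\sum_\xi\sigma_\xi f(U_\xi)\Big|\le C\Psi .
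\end{equation}
Uniqueness implies $G$-invariance and continuous dependence. The function $u$ is Lipschitz by \eqref{proj}. Statements (b) and (c) follow from $|u|\le CW$ and \eqref{bounds}.

By Lemma \ref{weights}(iv), $\int\Psi\le CD^{-4}\mathfrak n$. In the original variables this means that $\eps^{-1}\big(F-\sum\sigma_\xi f(U_\xi)\big)$ is $O(\delta^4)$ in $L^1$. By \eqref{mom}, the measure $c_N\eps^{-1}\sigma_\xi f(U_\xi)$ has mass $\sigma_ja_je^{st_j/2}z_{j,i}/(Q\mathfrak n)$ for $\xi\in\Xi_{j,i}$. Each orbit has $\mathfrak n$ points and becomes equidistributed, and $\sum_iz_{j,i}=Q+o(1)$. This proves (a). \qed

\section{Expansion of the reduced equations}\label{expa}

In this section we prove Proposition \ref{P2}. In Steps 1--3 we keep the variables of Section \ref{redu}. By (G2) and the $G$-invariance, the vector $(c_{\xi,1},\dots,c_{\xi,N})$ equals $c_{\xi,r}\,\xi/|\xi|$ for some number $c_{\xi,r}$. The numbers $c_{\xi,0}$ and $c_{\xi,r}$ are constant on each orbit.

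\medskip
{\it Step 1. The multipliers.} Let $\Theta_\xi=\sum_{\xi'\ne\xi}\sigma_{\xi'}U_{\xi'}$. As in \eqref{test},
\[
\int Z_{\xi,q}\Big(F-\sum_{\xi'}\sigma_{\xi'}f(U_{\xi'})-f'(U_\xi)\phi\Big)=0 .
\]
By \eqref{bounds} and Lemma \ref{weights}(iii),(v), the integral over the complement of $B(\xi,\kappa D)$ is $O(D^{-N})$. Inside this ball, $\Theta_\xi+\tilde h+\phi=O(D^{-s})$ and $\sum_{\xi'\neq\xi}f(U_{\xi'})=O(D^{-s-8})$, and
\[
f(u)-\sigma_\xi f(U_\xi)-f'(U_\xi)\phi=f'(U_\xi)(\Theta_\xi+\tilde h)+O(U_\xi^{p-2}D^{-2s}).
\]
Since $\int_{B(\xi,\kappa D)}U_\xi^{p-1}\le CD^{N-8}$, we obtain
\[
c_{\xi,q}\int\hat Z_{\xi,q}Z_{\xi,q}=-\int_{B(\xi,\kappa D)}f'(U_\xi)Z_{\xi,q}\,\Theta_\xi+O(D^{-N}).
\]
Now $f'(U_\xi)Z_{\xi,q}$ is a derivative of $f(U_{\mu,\xi})$ with respect to a parameter, and $|\nabla^k\Theta_\xi|\le CD^{-s-k}$ in the ball. We expand $\Theta_\xi$ at $\xi$ and use \eqref{mom}. Up to an error $O(D^{-s-3})$, the last integral equals
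\[
\frac{s\mu_\xi^{s/2-1}}{2c_N}\Big(\Theta_\xi+\frac{s+4}{4s}\mu_\xi^2\Delta\Theta_\xi\Big)(\xi)\quad\text{if }q=0,\qquad
\frac{\mu_\xi^{s/2}}{c_N}\,\partial_q\Theta_\xi(\xi)\quad\text{if }q\ge1 .
\]
We also have $\Delta|x|^{-s}=-2s|x|^{-s-2}$ and $U_{\mu,0}=\mu^{s/2}\big(|x|^{-s}-\frac s2\mu^2|x|^{-s-2}+O(|x|^{-s-4})\big)$. Hence $c_{\xi,0}$ and $c_{\xi,r}$ are nonzero multiples of
\begin{gather}
\sum_{\xi'\ne\xi}\sigma_{\xi'}\mu_{\xi'}^{s/2}\Big(\frac1{|\xi-\xi'|^{s}}-\frac{s\mu_{\xi'}^2+(s+4)\mu_\xi^2}{2|\xi-\xi'|^{s+2}}\Big)+O(D^{-s-3}),\label{c0}\\
\sum_{\xi'\ne\xi}\sigma_{\xi'}\mu_{\xi'}^{s/2}\,\frac{(\xi-\xi')\cdot\xi/|\xi|}{|\xi-\xi'|^{s+2}}+O(D^{-s-3}),\label{cr}
\end{gather}
respectively. For $\xi\in\Xi_{j,i}$, let $\mathcal A_{j,i}$ be \eqref{c0} divided by $\sigma_ja_je^{-st_j/2}D^{-s}$. Let $\mathcal B_{j,i}$ be \eqref{cr} divided by $\sigma_ja_je^{-(s+2)t_j/2}D^{-s-1}$. These are continuous functions of $(\mathbf p,h)$.

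\medskip
{\it Step 2. The lattice sums.} Fix $j$ and drop it from the notation. Let $k_1\to\infty$ with $\delta$ fixed, and measure lengths in units of $e^tD$. By (G1), the points of $\Xi$ seen from $\xi$ converge to a flat configuration, with squared distances
\[
|P_i-P_{i'}+v|^2+m^2H_j^2+(y_i-y_{i'})^2,\qquad v\in\mathbb Z\times L_\delta\mathbb Z,\quad m\in\mathbb Z .
\]
Here $H_0=H_\delta$ and $H_\pm=H_\delta/2$. The radial components of $\xi-\xi'$ converge to $y_i-y_{i'}$. By \eqref{count}, the tails of the sums are uniformly small. So for $k_1$ large we may replace the sums by their flat limits, with an error $O(\delta^3)$.

The terms $(y_i-y_{i'})^2$ also contribute $O(\delta^3)$. By comparison with an integral, the layers $m\neq0$ contribute $c_sL_*^{-1}H_j^{2-s}(1+o(1))$ to the sums with exponent $s$. They contribute $o(1)$ to the sums with exponent $s+2$. Put $\beta_0=\beta$ and $\beta_\pm=2^{s-2}\beta$. Using \eqref{tune}, we find
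\begin{align*}
\mathcal A_i&=(S(L)z)_i+\frac{\beta_j\delta^2}{Q}-\delta^2a^{4/s}\sum_{i'}T_{ii'}b_{i'}\Big(\frac s2|b_{i'}|^{4/s}+\frac{s+4}2|b_i|^{4/s}\Big)+o(\delta^2),\\
\mathcal B_i&=\sum_{i'}T_{ii'}b_{i'}(y_i-y_{i'})+o(\delta^{3/2}),
\end{align*}
where $T$ and $b$ are evaluated at $L_*$. This gives \eqref{E2}. Since $b(L)\cdot S(L)z=\lambda(L)$ and $T$ is symmetric,
\[
b(L)\cdot\mathcal A=\delta^2\big(-\beta-\Sigma+\beta_j+\Sigma a^{4/s}\big)+o(\delta^2).
\]
By the definition of $\beta$, we have $\beta+\Sigma-\beta_j=\Sigma(a_j^*)^{4/s}$. This proves \eqref{E1}.

\medskip
{\it Step 3. The last multiplier.} If $\mathcal A_j=0$ and $\mathcal B_j=0$, the only multiplier left on the $j$-th shell is $c_{\xi,r}$ for $\xi\in\Xi_{j,0}$. Let $\hat Z_{\xi,r}$ and $Z_{\xi,r}$ be the corresponding radial combinations. By invariance, $\mathcal P_j$ is a positive multiple of $c_{\xi,r}\int\hat Z_{\xi,r}\Lambda u$. We have $|\xi|\to\infty$, and $u-\sigma_\xi U_\xi=o(1)$ on the support of $\hat Z_{\xi,r}$. An integration by parts gives
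\[
\int\hat Z_{\xi,r}\Lambda u=-\sigma_\xi|\xi|\Big(\int\hat Z_{\xi,r}Z_{\xi,r}+o(1)\Big)\ne0 .
\]
Thus $\mathcal P_j=0$ implies $c_{\xi,r}=0$.

\medskip
{\it Step 4. The forces between the shells.} We return to the original variables. Put $\mathbf F=c_NF/\eps$ and $\mathbf F_j=1_{\mathcal R_j}\mathbf F$, so that $u/\eps=h+|x|^{-s}*\mathbf F$. By \eqref{poh1} and Proposition \ref{P1}(b), $\int_{\mathcal R_j}f(u)\Lambda u=O(\eps^{p+1})$. Therefore
\[
\mathcal P_j=\int\mathbf F_j\,\Lambda\big(|x|^{-s}*\mathbf F_j\big)+\int\mathbf F_j\,\Lambda h+\int\mathbf F_j\,\Lambda\big(|x|^{-s}*(\mathbf F-\mathbf F_j)\big)+o(1).
\]
The first integral is exactly zero, because the kernel $(x\cdot\nabla_x+\frac s2)|x-y|^{-s}$ is antisymmetric in $(x,y)$. The second is $O(R^{-5})$, by Proposition \ref{P1}(a) and the definition of $\mathcal H$. In the third, $\mathbf F-\mathbf F_j$ tends to zero uniformly in a neighbourhood of $\overline{\mathcal R}_j$. So Proposition \ref{P1}(a) shows that it equals
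\[
\sum_{j'\ne j}\int\Lambda\big(|x|^{-s}*\mathsf m_{j'}\big)\,d\mathsf m_j+o(1).
\]
For unit vectors $x,y$ we have
\[
e^{s(t+t')/2}|e^tx-e^{t'}y|^{-s}=\big(2\cosh(t-t')-2x\cdot y\big)^{-s/2},
\]
and $\Lambda$ acts on this expression as $\partial_t$. For $j=\pm$ the sum is therefore
\[
-a_\pm a_0\Gamma_Y'(t_\pm)+a_+a_-\Gamma_X'(t_\pm-t_\mp).
\]
Since $a_j=a_j^*+O(R^{-5})$, this proves \eqref{E3}. \qed

\section{The free boundary}\label{free}

In this section we prove Proposition \ref{P3}. Let $E=x\cdot\nabla$, so that $\Delta E^2=(E+2)^2\Delta$. Let $k\in\{0,2\}$. For a small $\varphi\in C^{k+2,1/2}(\Sp)$ and for $g\in C^{k,1/2}(\overline B_1)$, we solve in $\Omega_\varphi$ the two Dirichlet problems
\[
\Delta v=g\circ\Upsilon_\varphi^{-1},\qquad\Delta\psi=(E+2)^2v,\qquad v=\psi=0\ \text{ on }\partial\Omega_\varphi .
\]
We then define
\[
\mathcal M(\varphi,g)=\big(\partial_\nu\psi-(x\cdot\nu)^2\partial_\nu v\big)\circ\Upsilon_\varphi\in C^{k+1,1/2}(\Sp).
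\]
After pulling back to $B_1$, the coefficients depend smoothly on $\varphi$. By Schauder theory, $\mathcal M$ is a smooth map.

\medskip
{\it Step 1. Zeros of $\mathcal M$ give solutions.} Let $\bar v,\bar\psi$ be the extensions by zero. Let $w$ be the decaying solution of $\Delta w=\bar v$ in $\R^N$. Since $\bar v$ is Lipschitz, $w\in C^2(\R^N)$.

The singular parts of the distributions $\Delta\bar\psi$ and $(E+2)^2\bar v$ are the measures on $\partial\Omega_\varphi$ with densities $-\partial_\nu\psi$ and $-(x\cdot\nu)^2\partial_\nu v$. So $\mathcal M=0$ means that $\Delta\bar\psi=(E+2)^2\bar v=\Delta E^2w$ in $\R^N$. By Liouville's theorem, $E^2w=\bar\psi$. Hence, outside $\Omega_\varphi$, the function $w$ is affine in $\log|x|$ along each ray. Since it decays, it vanishes there.

Each $\partial_{ij}w$ now vanishes on $\partial\Omega_\varphi$, and its Laplacian in $\Omega_\varphi$ is $\partial_{ij}v\in C^{0,1/2}$. Thus $\partial_{ij}w\in C^{2,1/2}(\overline\Omega_\varphi)$, with continuous dependence on the data.

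\medskip
{\it Step 2. The radial solution.} At $(0,F_*)$ we obtain a radial function $v_*$ with $\gamma:=v_*'(1)=1/|\Sp|$ and
\[
\int_{B_1}v_*=\frac1{2N}\int(|x|^2-1)F_*=0 .
\]
By Newton's theorem, the corresponding $w_*$ vanishes outside $B_1$. Hence $\psi_*=E^2w_*$ and $\psi_*'(1)=w_*'''(1)=\gamma$, where derivatives are taken from inside. So $\mathcal M(0,F_*)=0$. The equations for $v_*$ and $\psi_*$ also give
\[
\psi_*''(1)-v_*''(1)=\big((E+2)^2v_*\big)(1)=(6-N)\gamma .
\]

\medskip
{\it Step 3. The linearization.} Recall that $F_*\circ\Upsilon_\varphi^{-1}=F_*$. In the direction of a spherical harmonic $\mathcal Y$ of degree $\ell$, the shape derivatives solve $\Delta\dot v=0$ and $\Delta\dot\psi=(E+2)^2\dot v$, with $\dot v=\dot\psi=-\gamma\mathcal Y$ on $\Sp$. Thus
\[
\dot v=-\gamma r^\ell\mathcal Y,\qquad
\dot\psi=-\gamma\Big(r^\ell+\frac{(\ell+2)^2}{2(2\ell+N)}(r^{\ell+2}-r^\ell)\Big)\mathcal Y .
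\]
Consequently
\[
\partial_\varphi\mathcal M(0,F_*)\mathcal Y=\dot\psi_r-\dot v_r+\big(\psi_*''(1)-v_*''(1)-2\gamma\big)\mathcal Y=-\gamma\,\frac{(\ell+N-2)^2}{2\ell+N}\,\mathcal Y .
\]
Let $\mathsf N$ be the Dirichlet-to-Neumann map of the ball, whose eigenvalues are the integers $\ell$. We have shown that
\[
\partial_\varphi\mathcal M(0,F_*)=-\gamma(\mathsf N+N-2)(2\mathsf N+N)^{-1}(\mathsf N+N-2).
\]
For $c>0$, the operator $\mathsf N+c$ is an isomorphism from $C^{k+2,1/2}(\Sp)$ onto $C^{k+1,1/2}(\Sp)$, by Schauder theory for the Robin problem. So the same is true of $\partial_\varphi\mathcal M(0,F_*)$.

The implicit function theorem with $k=0$ gives $\varphi_g$, and Step 1 gives $w_g$. Local uniqueness implies equivariance. It also shows that $\varphi_g$ coincides with the solution obtained for $k=2$ when $g$ is close to $F_*$ in $C^{2,1/2}$. \qed

\section{Appendix}

We first give the estimates for the weights of Section \ref{redu}. Let $\Phi_\xi$ and $\Psi_\xi$ denote the individual terms of $\Phi$ and $\Psi$.

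\begin{lemma}\label{weights}
The following estimates hold.
\begin{itemize}
\item[(i)] In $B(\xi,\kappa D)$, the weights $W$, $\Phi$ and $\Psi$ are comparable to $r_\xi^{-s}$, $D^{-s}r_\xi^{-4}$ and $D^{-s}r_\xi^{-8}$, respectively.
\item[(ii)] $\Phi\le CD^{-4}W$ everywhere, and $W^p\le C\Psi$ outside the balls $B(\xi,\kappa D)$.
\item[(iii)] $W^{p-1}\Phi\le C\big((\min_\xi r_\xi)^{-4}+D^{-4}\big)\Psi$.
\item[(iv)] $\int\Psi_\xi\le CD^{-4}$ and $\K\Psi_\xi\le C\Phi_\xi$.
\item[(v)] $\int_{\{r_\xi\ge T\}}\Psi\,r_\xi^{-s}\le C(T^{-4}+D^{-4})D^{-s}$ for $T\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{count}, in $B(\xi,\kappa D)$ the points $\xi'\neq\xi$ contribute at most $CD^{-s}$, $CD^{-s-4}$ and $CD^{-s-8}$ to the three sums. This gives (i).

The first inequality in (ii) holds term by term. If $r=\operatorname{dist}(x,\Xi)\ge\kappa D$, then \eqref{count} gives $W\le Cr^{-s}(r/D)^3$, while $\Psi\ge C^{-1}D^{-7/2}r^{-s-9/2}$. Hence $W^p/\Psi\le C(r/D)^{3p-7/2}\le C$, because $p\le7/6$. This proves (ii). Estimate (iii) follows from (i) and (ii).

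For (iv), note that $\Psi_\xi\le CD^{-s}r_\xi^{-8}$ and $\Psi_\xi\le CD^{-7/2}r_\xi^{-N-1/2}$. These bounds give the estimate of the integral. The first of them gives $\K\Psi_\xi\le CD^{-s}r_\xi^{-4}$, which is enough when $r_\xi\le D$. When $r_\xi\ge D$, we split the convolution at $|y-x|=r_\xi/2$ and obtain
\[
\K\Psi_\xi\le Cr_\xi^{-s}\int\Psi_\xi+CD^{-7/2}r_\xi^{-s-1/2}\le CD^{-4}r_\xi^{-s}.
\]
In (v), the term $\Psi_\xi$ contributes at most $CD^{-s}T^{-4}$. By (iv), the other terms contribute at most $C\sum_{\xi'\ne\xi}\Phi_{\xi'}(\xi)\le CD^{-s-4}$.
\end{proof}

In the two remaining proofs, $o(1)$ and $\sim$ refer to $s\to\infty$.

\medskip
\noindent{\it Proof of Lemma \ref{lattice}.}
Let $d_1=L/2$ and $d_2=\frac12\sqrt{1+L^2}$. The nearest neighbours dominate each sum, uniformly for $L\in[1.2,1.3]$:
\begin{gather*}
S_{ii}\sim2,\qquad S_{01}\sim2d_1^{-s},\qquad S_{02}\sim4d_2^{-s},\qquad S_{12}\sim2\cdot2^s,\\
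T_{ii}\sim2,\qquad T_{01}\sim d_1^{-2}S_{01},\qquad T_{02}\sim d_2^{-2}S_{02},\qquad T_{12}\sim4S_{12}.
\end{gather*}
So $\mathsf S$ is invertible, and the last two rows of $Sb=(\lambda,0,0)$ determine $b_1$ and $b_2$. Since $d_1<d_2<2d_1$, we find
\[
b_1\sim-\frac{S_{02}}{S_{12}}\sim-2(2d_2)^{-s},\qquad b_2\sim-\frac{S_{01}}{S_{12}}\sim-(2d_1)^{-s}.
\]
Both tend to zero, which proves (i). The first row gives
\[
\lambda=2+o(1)-(2+o(1))\frac{S_{01}S_{02}}{S_{12}},\qquad\frac{S_{01}S_{02}}{S_{12}}\sim4(2d_1d_2)^{-s}.
\]
We have $2d_1d_2<0.94$ at $L=1.2$ and $2d_1d_2>1.06$ at $L=1.3$. So $\lambda(1.2)<0<\lambda(1.3)$, and we let $L_*$ be the first zero of $\lambda$.

At $L_*$ we have $S_{01}S_{02}/S_{12}\to1$ and $2d_1d_2\to1$. The limits $\kappa_i$ of $d_i^2$ satisfy $\kappa_1\kappa_2=\kappa_2-\kappa_1=\frac14$. Hence $\kappa_1+\kappa_2=\frac{\sqrt{17}}4$ and $\kappa_1^2+\kappa_2^2=\frac9{16}$. Moreover,
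\[
b_1T_{01}\to-4\kappa_2,\qquad b_2T_{02}\to-4\kappa_1,\qquad b_1b_2T_{12}\to4,\qquad|b_i|^{4/s}\to\kappa_i^2\quad(i=1,2).
\]
Therefore
\[
-\frac\Sigma{s+2}\to2-4(\kappa_1+\kappa_2)+\kappa_1^2(4-4\kappa_2)+\kappa_2^2(4-4\kappa_1)=\frac{17-5\sqrt{17}}4<0,
\]
which is (ii). Finally, multiply the $i$-th row of $\mathsf T$ by $b_i$. The resulting matrix converges to
\[
\begin{pmatrix}4-4\kappa_2&-4\\-4&4-4\kappa_1\end{pmatrix},
\]
whose determinant is $4-4\sqrt{17}\neq0$. This proves (iii). \qed

\medskip
\noindent{\it Proof of Lemma \ref{shells}.}
On the support of $\mathsf m_X\times\mathsf m_\bullet$, the maximum of $x\cdot y$ is $c_X=1$ if $\bullet=X$, and $c_Y=1/\sqrt2$ if $\bullet=Y$. For each $\theta>0$, the set $\{x\cdot y>c_\bullet-\theta\}$ has measure at least $c(\theta)/l$, with $c(\theta)>0$ independent of $l$. Differentiate under the integral sign and apply Laplace's method. We find that $\Gamma_\bullet'<0$ for $t>0$ and that, uniformly on $[0.1,2]$,
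\begin{equation}\label{laplace}
|\Gamma_\bullet'(t)|^{2/s}\to\frac1{2\cosh t-2c_\bullet},\qquad
\frac{\Gamma_\bullet''(t)}{s|\Gamma_\bullet'(t)|}\to\frac{\sinh t}{2\cosh t-2c_\bullet}.
\end{equation}
For $t\in[0.1,1]$ put $A=\Gamma_Y'(t)/\Gamma_X'(2t)>0$, so that $\mathcal F_\pm(-t,t)=0$. The Jacobian matrix at $(-t,t)$ is symmetric, with eigenvalues
\[
-A\,\Gamma_Y''(t)\qquad\text{and}\qquad A|\Gamma_Y'(t)|\Big(\frac{2\Gamma_X''(2t)}{|\Gamma_X'(2t)|}-\frac{\Gamma_Y''(t)}{|\Gamma_Y'(t)|}\Big).
\]
By \eqref{laplace}, the first is negative for large $s$. The bracket in the second, divided by $s$, tends to
\[
\coth t-\frac{\sinh t}{2\cosh t-\sqrt2}.
\]
This is positive, because $2\cosh t-\sinh t\ge\sqrt3$. So for fixed large $s$ the inverse matrix is bounded on $[0.1,1]$.

Next, \eqref{laplace} gives
\[
\Big(2A\cosh\frac{st}2\Big)^{2/s}\to\frac{4e^t\sinh^2t}{2\cosh t-\sqrt2}.
\]
The limit is less than $0.1$ at $t=0.1$ and greater than $8$ at $t=1$. Hence $m_0(0.1)>0>m_0(1)$ for large $s$. Fix such an $s$. For large $R$, the function $R^2m_0-m_2$ changes sign on $[0.1,1]$, and we let $t_R$ be one of its zeros. The function $m_2-m_0$ is negative and bounded away from zero on $[0.1,1]$. Therefore $m_0(t_R)=O(R^{-2})$, and $m_2(t_R)$ is bounded and bounded away from zero. Finally, $A=(1-m_0)/(2\cosh\frac{st_R}2)$ lies in $(C_0^{-1},1)$ for large $R$. \qed

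\end{document}
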